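\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\WW}{\mathcal W}
\newcommand{\KK}{\mathcal K}
\newcommand{\Det}{{\det}'\Delta}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcounter{remnr}
\newenvironment{remark}{\par\medskip\noindent\refstepcounter{remnr}{\sf Remark~\arabic{remnr}.\ }}{\hfill$\diamond$\par\medskip}

\begin{document}

\title[The Euler characteristic and multiplicative chaos]{The Euler characteristic in the left tail of multiplicative chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{quote}
{\small {\bf Abstract:} We consider the total mass $W$ of the Gaussian multiplicative chaos on a closed surface, a continuous counterpart of the martingale limit of a branching process. For every smooth metric of unit area and every $\gamma\in(0,2)$ we prove that
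$$\P\{W<\e\}\sim 2\rho^{\chi}\sqrt{\Det}\;t^{-\chi/12}e^{-t},\qquad t=\kappa\e^{-4/\gamma^2},$$
as $\e\downarrow0$. Here $\chi$ is the Euler characteristic, $\Det$ is the determinant of the Laplacian, and $\kappa,\rho$ depend only on $\gamma$. If a Gaussian constant is added to the field, the tail takes the form found by Sidorova for Galton--Watson processes with immigration, with no oscillations and with a topological correction. Finally, we locate the first generation in which the conditioned chaos departs from the area measure.}
\end{quote}

\medskip
{\small {\bf AMS Subject Classification:} Primary 60G57. Secondary 60F10, 60J80, 58J52.}

\section{Introduction and main results}

\subsection{Martingale limits of Galton--Watson processes}

Two questions have guided the study of small values of the martingale limit $W_{\rm GW}$ of a supercritical Galton--Watson process. How fast does its distribution function decay at zero? What does the tree look like when the limit is forced to be small?

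If an individual can have a single child, the decay is polynomial~\cite{Du,BB}. In the \emph{B\"ottcher case}, where everyone has at least two children, the logarithmic asymptotics of~\cite{BB} was refined by Fleischmann and Wachtel~\cite{FW} to
\begin{align}\label{fw}
\P\{W_{\rm GW}<\e\}\sim P_1(\e)\,\e^{\alpha/2}\exp\{-P_2(\e)\e^{-\alpha}\},
\end{align}
with $\alpha>0$ and multiplicatively periodic functions $P_1,P_2$. Immigration produces a third, lognormal, regime~\cite{CLR}. For the limit $\WW_{\rm GW}$ in that regime, Sidorova~\cite{Si} proved that
\begin{align}\label{sid}
\P\{\WW_{\rm GW}<\e\}\sim\exp\Big\{-c_0\omega^2+\omega P_3(\omega)-\frac12\log\omega+P_4(\omega)\Big\},
\end{align}
where $\omega-\log\omega=\log(1/\e)+{\rm const}$ and $P_3,P_4$ are periodic. In all three regimes the conditioned tree branches minimally up to a generation that stays within a tight distance of a deterministic scale~\cite{BGMS,Si}.

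The formulas \eqref{fw} and \eqref{sid} are extracted from the functional equation which the tree imposes on the Laplace transform. Kahane's continuous cascades~\cite{Ka} have no underlying tree and no such equation. We show that results of the same precision hold for the two-dimensional continuous cascade built from the free field.

\subsection{Gaussian multiplicative chaos}

Let $\Sigma$ be a closed connected surface with a smooth Riemannian metric of area one and Euler characteristic $\chi$. Let $\lambda_j$, $j\ge1$, be the non-zero eigenvalues of $-\Delta$, with orthonormal eigenfunctions $e_j$. We write $\Det=e^{-\zeta'(0)}$, where $\zeta(w)=\sum_j\lambda_j^{-w}$ is continued analytically. The \emph{Gaussian free field} is
$$X=\sum_{j\ge1}\sqrt{2\pi/\lambda_j}\;\xi_je_j,$$
where the $\xi_j$ are independent standard Gaussian variables. Its covariance is $G(x,y)=-\log d(x,y)+O(1)$. Fix $\gamma\in(0,2)$ and denote by $X_r(x)$ the average of $X$ over the circle of radius $r$ around $x$. The \emph{multiplicative chaos} and its total mass are
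$$M=\lim_{r\downarrow0}r^{\gamma^2/2}e^{\gamma X_r}\,d{\rm vol},\qquad W=M(\Sigma),$$
see~\cite{BP}. The variable $W$ is the limit of the positive martingale $\E[W\,|\,\xi_1,\dots,\xi_n]$. We also consider the field $X+\mathcal N$, where $\mathcal N$ is an independent centred Gaussian variable of variance $\theta>0$. Its total mass is
$$\WW=e^{\gamma\mathcal N}W.$$

The right tail of multiplicative chaos is known up to asymptotic equivalence~\cite{Wo}. For the left tail this is the case in exactly solvable one-dimensional models, notably on the circle, where the Fyodorov--Bouchaud formula~\cite{FB,Re} gives the whole law. In dimension two the results we are aware of in the literature are bounds. Lognormal bounds and negative moments are studied in~\cite{DS,GHSS,TW}. For fields of mean zero, Lacoin, Rhodes and Vargas~\cite{LRV} proved an upper bound $\exp\{-\e^{-4/\gamma^2+o(1)}\}$, and Barashkov, Oikarinen and Wong~\cite{BOW} obtained upper and lower bounds on tori. For the analogous cascade on a regular tree, Hofstetter and Zeitouni~\cite{HZ} found the logarithmic asymptotics of the Laplace transform along geometric sequences.

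\subsection{Main results}

Our first theorem gives the left tail of $W$ up to a factor tending to one.

\begin{theorem}\label{main1}
There are constants $\kappa,\rho\in(0,\infty)$, depending only on $\gamma$, such that for every $\Sigma$, as $\e\downarrow0$,
\begin{align*}
\P\{W<\e\}\sim\Lambda\,t^{-\chi/12}e^{-t},\qquad\text{where}\quad t=\kappa\e^{-4/\gamma^2},\quad\Lambda=2\rho^{\chi}\sqrt{\Det}.
\end{align*}
\end{theorem}

\begin{remark}
This is the B\"ottcher behaviour~\eqref{fw} with $\alpha=4/\gamma^2$ and without oscillations. The exponential rate does not depend on the surface, the power $\e^{\chi/(3\gamma^2)}$ depends only on its topology, and the metric enters only through the determinant. For a flat torus of modulus $\tau$ the prefactor is $2\sqrt{{\rm Im}\,\tau}\,|\eta(\tau)|^2$ for every $\gamma$, where $\eta$ is the Dedekind function. We obtain $\kappa$ and $\rho$ as limits and do not have closed formulas for them. The critical value $\gamma=2$ is not covered.
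\end{remark}

\begin{remark}
For a positive integer $N$, the moment $\E W^N$ is the partition function of a gas of $N$ particles with pair interaction $-\gamma^2G$. For the usual, repulsive, Coulomb gas, Jancovici, Manificat and Pisani~\cite{JMP} predicted a universal term $-\frac{\chi}{12}\log N$ in the logarithm of the partition function. A determinant is expected in the constant term, see also~\cite{ZW}. The expansion up to order $N$ was proved in the plane in~\cite{LS}. Proposition~\ref{moments} below establishes the counterpart of both predictions for $N\to-\infty$.
\end{remark}

To describe $\WW$, define $\omega\equiv\omega(\e)$ by
\begin{align}\label{omega}
\omega+\frac{\gamma^2}{4}\log\frac{\omega}{4\theta\kappa}=\log(1/\e).
\end{align}

\begin{theorem}\label{main2}
As $\e\downarrow0$,
$$\P\{\WW<\e\}\sim\exp\Big\{-\frac{\omega^2}{2\gamma^2\theta}-\frac{\omega}{4\theta}-\Big(\frac12+\frac{\chi}{12}\Big)\log\omega+\log\frac{\gamma\Lambda(4\theta)^{\chi/12}}{2}\Big\}.$$
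\end{theorem}

\begin{remark}
For $\chi=0$ this has exactly the form~\eqref{sid}, including the coefficient $-\frac12$, with constants in place of the periodic functions.
\end{remark}

We now turn to the conditioned chaos. Fix a smooth triangulation of $\Sigma$, and let $\mathcal T_n$ be the partition obtained by subdividing every triangle into four, at the midpoints of its sides, $n$ times. Write $\bar M=M/W$ and denote area by $|\cdot|$. For $\eta>0$ let
$$d_n=\sum_{Q\in\mathcal T_n}\big|\bar M(Q)-|Q|\big|,\qquad\KK=\min\{n:d_n>\eta\}.$$
Thus $\KK$ is the first generation in which the mass is split in a noticeably uneven way. It plays the role of the first non-minimal branching.

\begin{theorem}\label{main3}
For every sufficiently small $\eta$ there is $C$ such that, as $\e\downarrow0$,
\begin{align*}
\P\Big\{\big|\KK-\tfrac{2}{\gamma^2}\log_2(1/\e)\big|\le C\,\Big|\,W<\e\Big\}&\to1,\\
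\P\Big\{\big|\KK-\tfrac12\log_2\log(1/\e)\big|\le C\,\Big|\,\WW<\e\Big\}&\to1.
\end{align*}
\end{theorem}

\subsection{Ideas of the proofs}

We work with $\E W^{-s}$ rather than with the Laplace transform. This moment is the partition function of a log-concave measure on fields over $\Sigma$ dilated to area $s$. We join that measure to a massive Gaussian one along a path of log-concave measures. The Gaussian end supplies the determinant and the power $s^{-\chi/12}$. It remains to show that the rest of the path contributes only a multiple of $s$ and a multiple of $\chi$.

For this we prove that every measure on the path forgets its surroundings over distances that are a small power of $s$. Near any point we may then replace $\Sigma$ by an almost flat torus and expand to first order in the curvature. The Gauss--Bonnet theorem turns the curvature into $\chi$. Log-concavity finally converts the moments into the tail.

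The loss of memory is proved by running two Langevin dynamics with the same noise, an idea of Funaki and Spohn~\cite{FS}. The difficulty is that the potential is not uniformly convex and that its second derivative is a singular random measure. Convexity is also central to the related work~\cite{HZ,ABBD}.

Section~\ref{s2} collects standard facts and two preliminary lemmas. The tilted measures are introduced and estimated in Section~\ref{s3}, and the loss of memory is proved in Section~\ref{s4}. We compute the negative moments in Section~\ref{s5} and deduce the theorems in Section~\ref{s6}.

\section{Notation and preliminaries}\label{s2}

Positive constants $c,C$ may change from line to line and may depend on $\gamma$ and $\Sigma$. Let $\Sigma_L$ be $\Sigma$ with distances multiplied by $L$, and let $A=L^2$ be its area. Unless stated otherwise $L$ is large. The dilation does not change $X$. We put $\phi=z+X$, where $z$ is distributed according to Lebesgue measure on $\R$, and denote the resulting infinite measure by $\mathbf P$. On $\Sigma_L$ we write $\phi(f)=\int f\phi$ and
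$$M(f)=\lim_{r\downarrow0}\int f\,r^{\gamma^2/2}e^{\gamma\phi_r},\qquad S(f)=\lim_{r\downarrow0}\int f\,(\phi_r^2+\log r).$$
A subscript $X$ means that $\phi$ is replaced by $X$. Thus
$$M(1)=e^{\gamma z}L^{2+\gamma^2/2}W,\qquad S(1)=Az^2+S_X(1).$$

Every $p\in\Sigma_L$ is the centre of a \emph{normal chart}, in which the metric is $e^{2\sigma}|dx|^2$ with
\begin{align}\label{chart}
\sigma(x)=-\tfrac14K(p)|x|^2+O(|x|^3L^{-3}),\qquad|x|\le cL,
\end{align}
uniformly in $p$. Here $K=O(L^{-2})$ is the curvature of $\Sigma_L$. Such a chart is obtained from isothermal coordinates by removing the harmonic terms of degree at most two. A superscript $\circ$ refers to the Euclidean metric of a chart. For a coordinate square $B$ of side $\ell$ we write $\phi_B=\ell^{-2}\phi^\circ(1_B)$.

We use the following standard facts, see~\cite{BP}.

(F1) The measure $\mathbf P$ depends only on the conformal structure, and
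\begin{gather*}
\phi(f)=\phi^\circ(e^{2\sigma}f),\qquad M(f)=M^\circ(e^{(2+\gamma^2/2)\sigma}f),\\
S(f)=S^\circ(e^{2\sigma}f)+\int\sigma e^{2\sigma}f\,dx.
\end{gather*}

(F2) Given the field outside a union of disjoint coordinate discs or squares, inside each of them it is a harmonic function plus an independent Dirichlet free field.

(F3) The chaos mass of a non-empty open set has all negative moments.

(F4) Tile a coordinate square by cells of side $r$ with centres $x_i$. Fix a smooth radial probability density supported in the disc of radius $1/4$, and let $\eta_i$ be its rescaling to the $i$-th cell. For a suitable constant $c_*$, the measures
$$M^r=c_*r^{2+\gamma^2/2}\sum_ie^{\gamma\phi^\circ(\eta_i)}\eta_i\,dx$$
converge weakly to $M^\circ$, in probability for each $z$ (see~\cite{Sh}). Fix $p_0\in(1,4/\gamma^2)$. On the flat square torus $\mathbb T_R$ of side $R$, Kahane's inequality gives $\E M_X^r(Q)^{p_0}\le R^Cq^{2+\beta}$ for all squares $Q$ of side $q$, uniformly in $r\le1$, where $\beta=(p_0-1)(2-\gamma^2p_0/2)>0$.

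We also need two theorems on log-concavity. Pr\'ekopa's theorem~\cite{Pr} says that marginals of log-concave functions are log-concave. Harg\'e's inequality~\cite{Ha} says that if the law of a vector $Y$ has a log-concave density with respect to the law of a centred Gaussian vector $Y'$, then
\begin{align}\label{harge}
\E F(Y-\E Y)\le\E F(Y')\qquad\text{for all convex }F.
\end{align}
Both apply to the infinite-dimensional measures below. Indeed, replace $M$ and $S$ by their conditional expectations given $z,\xi_1,\dots,\xi_n$. Then $S(1)$ is convex in these variables, and $\log M(e^f)$ is jointly convex in them and in $f$. The resulting densities converge in $L^1$ by Jensen's inequality and martingale convergence. Log-concavity passes to the limit, and so does \eqref{harge} for continuous $F\ge0$ of finitely many linear functionals, by Fatou's lemma.

The next bound is close to the estimates of~\cite{LRV,BOW}. We include a proof in the form we need.

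\begin{lemma}\label{neg}
For all large $s$ we have $\log\E W^{-s}\le Cs\log s$.
\end{lemma}

\begin{proof}
We work on $\Sigma$ and put $r=s^{-1/2}$. Choose a maximal $4r$-separated set $\{p_i\}$. Its Voronoi cells $V_i$ have areas $w_i\asymp1/s$, which sum to one. Let $D_i$ and $D_i'$ be the discs of radii $r$ and $r/2$ in the normal chart at $p_i$. Let $h_i$ be the harmonic part of $X$ in $D_i$, and let $O_i=\sup_{D_i'}|h_i-h_i(0)|$. By (F1)--(F3) and scaling,
$$M_X(D_i')\ge c\,r^{2+\gamma^2/2}e^{\gamma(h_i(0)-O_i)}Y_i,$$
where the $Y_i$ are i.i.d.\ and have all negative moments. By concavity of the logarithm,
$$\log W\ge\sum_iw_i\log\frac{M_X(D_i')}{w_i}\ge-C\log s-\gamma F+\sum_iw_i\log Y_i,$$
where $F=\sum_iw_i(O_i-h_i(0))$.

Evaluate these functionals at a function $f\in H^1$ of mean zero in place of $X$. The trace and Poincar\'e inequalities bound both $O_i$ and $|h_i(0)-w_i^{-1}\int_{V_i}f|$ by $C\|\nabla f\|_{L^2(B(p_i,4r))}$. These balls have bounded overlap, so the sublinear functional $F$ is $Cs^{-1/2}$-Lipschitz in the Dirichlet norm. In the same way $h_i-h_i(0)$ has bounded variance on the disc of radius $3r/4$, so $\E O_i\le C$ by the mean value property. Gaussian concentration gives $\E e^{2\gamma sF}\le e^{Cs}$. Since also $\E\prod_iY_i^{-2sw_i}\le e^{Cs}$, the Cauchy--Schwarz inequality completes the proof.
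\end{proof}

\begin{lemma}\label{gauss}
On $\Sigma_L$ we have $\E e^{-tS_X(1)}\le e^{CA\log L}$ for $0\le t\le1$. Moreover, with an absolute constant $c_1\in\R$,
$$\log\E e^{-S_X(1)/4\pi}=c_1A-\frac12\Big(\frac\chi6-1\Big)\log A+\frac12\log\Det+O(1/A).$$
\end{lemma}

\begin{proof}
Let $G_*(x)=\lim_{y\to x}(G(x,y)+\log d(x,y))$ on $\Sigma_L$, so that $G_*=\log L+O(1)$. Expanding in eigenfunctions,
\begin{align}\label{det2}
\log\E e^{-tS_X(1)/4\pi}=-\frac{t}{4\pi}\int G_*+\frac12\sum_j\Big[\frac{tA}{\lambda_j}-\log\Big(1+\frac{tA}{\lambda_j}\Big)\Big].
\end{align}
Since $\lambda_j\ge cj$, the summands are at most $C\min\{A/j,A^2/j^2\}$ for $t\le4\pi$. This proves the first claim.

Let $\Theta(u)=\sum_je^{-u\lambda_j}$. Writing $G$ as the time integral of the heat kernel gives
$$\frac1{2\pi}\int G_*=\lim_{t_0\downarrow0}\Big[\int_{t_0}^\infty\Theta(t/A)\,dt-\frac A{4\pi}\log\frac1{t_0}\Big]+c_2A$$
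with an absolute constant $c_2$. We also have $\lambda^{-1}-\log(1+\lambda^{-1})=\int_0^\infty e^{-t\lambda}\big(1-\frac{1-e^{-t}}t\big)dt$. Hence the value of~\eqref{det2} at $t=1$ is
$$-\frac12\lim_{t_0\downarrow0}\Big[\int_{t_0}^\infty\Theta(t/A)\frac{1-e^{-t}}t\,dt-\frac A{4\pi}\log\frac1{t_0}\Big]-\frac{c_2A}2.$$
By~\cite{MS}, $\Theta(u)=\frac1{4\pi u}+\zeta_01_{\{u\le1\}}+\Theta_0(u)$, where $\zeta_0=\frac\chi6-1$ and $\Theta_0(u)=O(\min\{u,1/u\})$. The three terms contribute to the limit, respectively, an absolute multiple of $A$, the quantity $\zeta_0(\log A+\gamma_{\rm E})+O(1/A)$ with Euler's constant $\gamma_{\rm E}$, and $\int_0^\infty\Theta_0(u)\frac{du}u+O(1/A)$. Finally, the Mellin transform of $\Theta$ gives $\zeta'(0)=\zeta_0\gamma_{\rm E}+\int_0^\infty\Theta_0(u)\frac{du}u$.
\end{proof}

\section{The tilted measures}\label{s3}

For $m,\mu\in[0,1]$, not both zero, define on $\Sigma_L$
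$$V=-\gamma\phi(1)+\mu M(1)+\frac{m^2}{4\pi}S(1),\qquad Z(m,\mu)=\int e^{-V}d\mathbf P,\qquad d\nu=\frac{e^{-V}d\mathbf P}{Z(m,\mu)}.$$
We write $\nu[\,\cdot\,]$ for expectation under $\nu$. Integrating over $z$ gives
\begin{align}\label{ZW}
Z(0,1)=\gamma^{-1}\Gamma(A)\,A^{-(1+\gamma^2/4)A}\,\E W^{-A}.
\end{align}
Let $d\P_s=W^{-s}d\P/\E W^{-s}$. For $(m,\mu)=(0,1)$ the same computation shows that, under $\nu$, the field $X$ has law $\P_A$ and $M(1)$ is an independent gamma variable with mean $A$. Gaussian integration by parts in the direction of a smooth function $f$ gives
\begin{align}\label{ward}
\nu\big[\phi(m^2f-\Delta f)\big]=2\pi\gamma\Big(\int f-\nu[\mu M(f)]\Big).
\end{align}
Let $\|F\|_{\psi}=\inf\{b>0:\nu[e^{|F|/b}]\le2\}$. The norm $H^{-1}(D)$ is dual to the Dirichlet norm on $H_0^1(D)$.

\begin{lemma}\label{crude}
Let $m\in[0,1]$ and $e^{-\log^2L}\le\mu\le1$.

(a) $\nu\{|z|>C\log^2L+y\}\le e^{-A-\gamma Ay/2}$ for all $y\ge0$.

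(b) If $|f|\le1$, then $\phi(f)$, $\mu M(f)$ and $m^2S(f)$ have $\psi$-norm at most $L^C$. The variables $S(f)$ and $\|\phi\|_{H^{-1}(D)}$ have $L^8(\nu)$-norm at most $L^C$, for any coordinate square $D$ of side at most $L$ on which $|\sigma|\le1$.
\end{lemma}

\begin{proof}
Restrict $z$ to the unit interval with right endpoint $-\frac\gamma2\log L$. There the mean of $M(1)$ is at most $CA$, so Jensen's inequality gives $Z\ge e^{-CA\log^2L}$.

Let $\pi_0$ be the probability measure proportional to $e^{-\gamma A|z|-m^2Az^2/4\pi}d\mathbf P$. Integrating over $z$ and using Lemmas~\ref{neg} and~\ref{gauss} with the Cauchy--Schwarz inequality,
$$Z^2\int\Big(\frac{d\nu}{d\pi_0}\Big)^2d\pi_0\le C\!\!\sum_{s\in\{A,3A\}}\!\!\Gamma(s)\,\E\big[(\mu W)^{-s}e^{-m^2S_X(1)/2\pi}\big]\le e^{CA\log^2L}.$$
Consequently $|\log Z|\le CA\log^2L$, and $\nu(E)\le e^{CA\log^2L}\pi_0(E)^{1/2}$ for every event $E$. This implies (a), since $\pi_0\{|z|>y\}\le e^{-\gamma Ay}$.

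Under $\pi_0$ the variables $\phi(f)$, $m^2S(f)$, $|S(f)|^{1/2}$ and $\|\phi\|_{H^{-1}(D)}$ have tails bounded by $2e^{-y/L^C}$. Indeed, $z$ and $m^2z^2$ have such tails, and the remaining terms are Gaussian or quadratic in Gaussian variables. By the last inequality for $\nu(E)$, the same holds under $\nu$ with a larger $C$. Finally, the bound on $|\log Z|$ also holds for $\mu/2$, so $\nu[e^{\mu M(1)/2}]=Z(m,\mu/2)/Z(m,\mu)\le e^{L^3}$. By Jensen's inequality $\|\mu M(1)\|_\psi\le CL^3$.
\end{proof}

The potential is flat where the field is very negative. The next lemma excludes such regions, without using any symmetry of $\Sigma$.

\begin{lemma}\label{low}
Let $m\in[0,1]$ and $\mu=1$. For a square $B$ of side $\ell\in[\log^5L,L^{1/2}]$ in a normal chart, $\nu\{\phi_B<-\ell\}\le e^{-\ell}$.
\end{lemma}

\begin{proof}
Let $\nu^*$ be the probability measure proportional to $e^{-z^2/2}\nu$. It has a log-concave density with respect to the Gaussian field with covariance $G+1$. By Lemma~\ref{crude}(a), $\nu^*[z]\le C\log^2L$ and
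\begin{align}\label{star}
\nu(E)\le e^{-A}+e^{C\log^4L}\nu^*(E)\qquad\text{for every event }E.
\end{align}
Let $\mathfrak m=\nu^*[\phi]$, a distribution, and $\mathfrak a=\nu^*[M]$, a finite measure. As in~\eqref{ward},
\begin{align}\label{pde}
\Delta\mathfrak m=m^2\mathfrak m+2\pi\gamma(\mathfrak a-1)+2\pi\nu^*[z]/A.
\end{align}
By elliptic regularity $\mathfrak m\in L^2$. Since $\mathfrak a\ge0$ and $G$ is bounded below, $\mathfrak m$ is bounded above. By~\eqref{harge},
$$\nu^*\big[r^{\gamma^2/2}e^{\gamma\phi_r(x)}\big]\le CL^{\gamma^2/2}e^{\gamma\mathfrak m_r(x)},$$
and Fatou's lemma gives $\mathfrak a\le CL^{\gamma^2/2}e^{\gamma\mathfrak m}$. In particular $\mathfrak a$ has a bounded density, so $\mathfrak m$ is continuous.

For a large constant $C_1$, equation~\eqref{pde} now shows that $\Delta\mathfrak m\le-\pi\gamma$ on the open set $\{\mathfrak m<-C_1\log L\}$. If this set were non-empty it would contain a point of global minimum, which is impossible. Hence $\mathfrak m\ge-C_1\log L$. The Gaussian variance of $\phi_B$ is at most $C\log L$, so~\eqref{harge} gives $\nu^*\{\phi_B<-\ell\}\le e^{-c\ell^2/\log L}$. It remains to use~\eqref{star}.
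\end{proof}

On a flat torus, translation invariance gives more. We denote the measure $\nu$ on $\mathbb T_R$ by $\nu_0$.

\begin{lemma}\label{flat}
Let $\mu=1$ and $m\le R^{-1/4}$, and let $B\subset\mathbb T_R$ be a square of side $\ell\asymp R^{1/10}$. For all sufficiently small $r\in2^{-\mathbb N}\ell$, the following hold with $\nu_0$-probability at least $1-e^{-c\ell}$:
\begin{align}\label{good}
\phi_B\le\ell,\qquad M^r(B)\ge\ell^2/8,\qquad M^r(Q)\le e^{\ell}\,2^{-\beta n/(2p_0)},
\end{align}
the last one for all $n\ge0$ and all dyadic subsquares $Q$ of $B$ of side $2^{-n}\ell$.
\end{lemma}

\begin{proof}
By Lemma~\ref{crude}(a) we may assume $z\le C\log^2R$. Under $\nu_0$ the field $X$ is centred, by translation invariance, and has a log-concave density with respect to $\P$, by Pr\'ekopa's theorem. Applying~\eqref{harge} to exponentials of $X_B$ gives the first bound. Applying it to the convex function $\sum_QM_X^r(Q)^{p_0}$, summed over squares of side $2^{-n}\ell$, shows by (F4) that its mean is at most $R^C2^{-\beta n}$. Markov's inequality and a sum over $n$ give the third bound.

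By Pr\'ekopa's theorem, the function $t\mapsto\log\nu_0[\exp\{-(e^t-1)M(B)\}]$ is concave on $[0,\infty)$. It vanishes at zero and has derivative $-\nu_0[M(B)]$ there. Translation invariance and~\eqref{ward} with $f=1$ give
$$\nu_0[M(B)]=\ell^2\Big(1-\frac{m^2\nu_0[z]}{2\pi\gamma}\Big)\ge\frac{\ell^2}2.$$
Taking $t=\log2$ we obtain $\nu_0[e^{-M(B)}]\le2^{-\ell^2/2}$, so $\nu_0\{M(B)\le\ell^2/4\}\le e^{-\ell^2/20}$. The second bound follows since $M^r(B)\to M(B)$ in probability.
\end{proof}

\section{Loss of memory}\label{s4}

Let $\delta>0$ be small, let $R$ be large, and let $L\in[R^{1/\delta},4R^{1/\delta}]$. In expressions of the form $R^C$ the exponent does not depend on $\delta$. We fix $\delta$ so small that the finitely many such expressions below are at most $L^{1/4}$. Put $\mu_R=e^{-\log^2R}$. The parameters $(m,\mu)$ range over the path
\begin{align}\label{path}
\{(m,1):0\le m\le1\}\cup\{(1,\mu):\mu_R\le\mu\le1\},
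\end{align}
and all estimates are uniform along it.

Take $p\in\Sigma_L$ and the normal chart~\eqref{chart}. Fix a smooth function $\psi_0$ with values in $[0,1]$, equal to one on $[-\frac14,\frac14]^2$ and supported in $(-\frac13,\frac13)^2$. Equip $\mathbb T_R$ with the metric $e^{2\tilde\sigma}|dx|^2$, where $\tilde\sigma(x)=\psi_0(x/R)\sigma(x)$. Let $\nu_1$ be the measure $\nu$ on $\Sigma_L$ and $\nu_2$ the measure $\nu$ on this curved torus. The two surfaces share the square $D=(-R/4,R/4)^2$ with its metric.

By (F1), the density $d\nu_2/d\nu_0$ is proportional to $e^{-U}$, where
\begin{align}\label{U}
U=-\gamma\phi^\circ(e^{2\tilde\sigma}-1)+\mu M^\circ(e^{(2+\gamma^2/2)\tilde\sigma}-1)+\frac{m^2}{4\pi}S^\circ(e^{2\tilde\sigma}-1).
\end{align}
Lemma~\ref{crude}(b) gives $\|U\|_\psi\le R^CL^{-2}$ under $\nu_0$. Hence the density is bounded in $L^2(\nu_0)$. Therefore Lemma~\ref{flat} holds for $\nu_2$ with a smaller $c$, and the moment bounds of Lemma~\ref{crude}(b) hold for $\nu_2$ in $L^4$.

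\begin{prop}\label{mix}
Let $f$ be supported in $\{|x|\le2\}$ with $\|f\|_{C^1}\le1$, and let $F$ be $\phi^\circ(f)$ or $S^\circ(f)$. Then $|\nu_1[F]-\nu_2[F]|\le L^{-3}$.
\end{prop}

\begin{proof}
Choose $\ell\asymp R^{1/10}$ so that $R/(4\ell)$ is an integer. Tile $D$ by \emph{boxes} of side $\ell$ and by cells of side $r\in2^{-\mathbb N}\ell$.

\smallskip\noindent\emph{Step 1: discretisation.} Define $\nu_j^r$ like $\nu_j$, but with $\mu M(D)$ replaced by
$$\sum_ib_ie^{\gamma\phi^\circ(\eta_i)},\qquad b_i=\mu c_*r^{2+\gamma^2/2}e^{(2+\gamma^2/2)\sigma(x_i)}.$$
The unnormalised densities are dominated by the one in which $M(D)$ is omitted. By (F3) this dominating density is integrable against all powers of the variables in Lemma~\ref{crude}(b) that do not involve $M$. By (F4), as $r\downarrow0$, the measures $\nu_j^r$ converge to $\nu_j$ in total variation, and the moments of those variables converge. So it suffices to compare $\nu_1^r$ and $\nu_2^r$, and for small $r$ we may use for them the estimates of Section~\ref{s3}.

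\smallskip\noindent\emph{Step 2: coupling.} Let $\mathcal A=-\Delta^\circ+m^2e^{2\sigma}$, and let $\mathcal C=2\pi\mathcal A^{-1}$ with Dirichlet conditions on $D$. Condition $\nu_j^r$ on the field outside $D$. By (F2), completing the square, the field in $D$ is $\phi_j=H_j+\Gamma_j$. Here $H_j$ is determined by the conditioning and solves $\mathcal AH_j=2\pi\gamma e^{2\sigma}$. The field $\Gamma_j$ has the centred Gaussian law with covariance $\mathcal C$, weighted by $\exp\{-\sum_ib_ie^{\gamma\phi_{j,i}}\}$, where $\phi_{j,i}=\phi_j^\circ(\eta_i)$.

The weight depends only on the vector $y^j=(\Gamma_j^\circ(\eta_i))_i$. Let $\mathsf C$ be the matrix with entries $\int\eta_i\,\mathcal C\eta_k\,dx$, and let $g^j=\mathsf C^{-1}y^j$. Then $\Gamma_j=\sum_ig_i^j\,\mathcal C\eta_i+\Gamma^\perp$, where $\Gamma^\perp$ is an independent Gaussian field whose law does not depend on $j$. The conditional law of $y^j$ is invariant for
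$$dy_i^j=-\big(g_i^j+\gamma b_ie^{\gamma\phi_{j,i}}\big)dt+\sqrt2\,dB_i.$$
The drift is minus the gradient of a uniformly convex function, so this equation has a unique stationary solution driven by a two-sided Brownian motion.

Sample $H_1,H_2$ independently, and use the same $\Gamma^\perp$ and the same Brownian motion for both $j$. At time zero this is a coupling of $\nu_1^r$ and $\nu_2^r$ restricted to $D$. We write $\mathrm E$ for its expectation. The difference $u=\phi_1-\phi_2$ is smooth in $D$. With $u_i=\int u\eta_i\,dx$,
$$\mathcal Au=2\pi\sum_i(g_i^1-g_i^2)\eta_i,\qquad\frac{du_i}{dt}=-(g_i^1-g_i^2)-\gamma b_ie^{\gamma\phi_{2,i}}(e^{\gamma u_i}-1).$$

Let $w$ be a Lipschitz function with compact support in $D$ which takes a constant value $w_i$ on the support of each $\eta_i$. Then
$$2\pi\sum_iw_i^2u_i(g_i^1-g_i^2)=\int\big(\nabla(w^2u)\cdot\nabla u+m^2e^{2\sigma}w^2u^2\big)dx.$$
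Given $H_1,H_2$, all moments of $y^1,y^2$ are finite, and the mean of $\sum_iw_i^2u_i^2$ is constant in time. Differentiating it and using Young's inequality, we get
\begin{align}\label{cacc}
\mathrm E\int w^2\,d\mathcal E\le C\,\mathrm E\int|\nabla w|^2u^2\,dx,
\end{align}
also conditionally on $H_1,H_2$. Here $\mathcal E$ is the positive measure
$$d\mathcal E=\Big(|\nabla u|^2+m^2u^2+\sum_ib_ie^{\gamma\phi_{2,i}}u_i(e^{\gamma u_i}-1)\eta_i\Big)dx.$$
The restriction on $w$ is harmless. There is a $2$-Lipschitz map that sends each cell onto itself and the support of each $\eta_i$ to $x_i$, and we compose all cut-off functions with it.

\smallskip\noindent\emph{Step 3: a Poincar\'e inequality.} We claim that for every box $B$,
\begin{align}\label{poinc}
\mathrm E\int_Bu^2\,dx\le R^{1/2}\,\mathrm E\,\mathcal E(B)+e^{-c\ell}.
\end{align}
This is clear if $m>R^{-1/4}$. Otherwise $\mu=1$. By Lemmas~\ref{low} and~\ref{flat}, outside an event of probability $e^{-c\ell}$ the field $\phi_2$ satisfies~\eqref{good} and the average $u_B$ of $u$ over $B$ is at least $-2\ell$. Assume this, and let $\varpi$ be the measure $M^r$ of $\phi_2$, restricted to $B$ and normalised.

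If $Q'$ is a dyadic child of $Q$, then $|u_{Q'}-u_Q|\le C\|\nabla u\|_{L^2(Q)}$. Telescoping over generations and using the Cauchy--Schwarz inequality in each of them,
$$\Big|\int u\,d\varpi-u_B\Big|\le C\|\nabla u\|_{L^2(B)}\sum_{n\ge0}\max_{Q\text{ of side }2^{-n}\ell}\varpi(Q)^{1/2}\le C\ell\,\|\nabla u\|_{L^2(B)},$$
where we used~\eqref{good} and $\varpi(Q)\le1$. So either $u_B^2\le C\ell^2\mathcal E(B)$, or $\bar u=\int u\,d\varpi$ satisfies $|\bar u-u_B|\le|u_B|/2$.

In the second case $\bar u\ge-3\ell$. Let $\Psi(t)=t^2$ for $t\ge-1$ and $\Psi(t)=-2t-1$ otherwise. This function is convex, $\Psi(t)\le Ct(e^{\gamma t}-1)$ for all $t$, and $t^2\le3\ell\,\Psi(t)$ for $t\ge-3\ell$. Jensen's inequality and $M^r(B)\ge\ell^2/8$ give
$$u_B^2\le C\ell\,\Psi(\bar u)\le C\ell^{-1}\mathcal E(B).$$
In both cases $u_B^2\le C\ell^2\mathcal E(B)$. On the exceptional event we use $\mathrm Eu_B^4\le L^C$. Since $\int_Bu^2\le C\ell^2\int_B|\nabla u|^2+\ell^2u_B^2$ and $C\ell^4\le R^{1/2}$, the claim follows.

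\smallskip\noindent\emph{Step 4: iteration.} Let $D_k=(-k\ell,k\ell)^2$, $E_k=\mathrm E\,\mathcal E(D_k)$ and $k_0=\lfloor R/(8\ell)\rfloor$. We first bound $E_{k_0}$ uniformly in $r$. Let $w$ be the square of a cut-off function equal to one on $D_{k_0}$, so that $|\nabla w|^2\le Cw$. Condition on $H_1,H_2$, so that $I=\mathrm E\int wu^2dx$ is finite. By~\eqref{cacc}, $\mathrm E\|\nabla(wu)\|_{L^2}^2\le CI$. By duality,
$$I\le\mathrm E\big[\|\nabla(wu)\|_{L^2}\|u\|_{H^{-1}(D)}\big]\le C\big(I\,\mathrm E\|u\|_{H^{-1}(D)}^2\big)^{1/2}.$$
Hence $I\le C\,\mathrm E\|u\|^2_{H^{-1}(D)}$. Removing the conditioning and using~\eqref{cacc} and Lemma~\ref{crude}(b), we obtain $E_{k_0}\le L^C$.

Next take $w$ equal to one on $D_k$ and to zero outside $D_{k+n}$, with $|\nabla w|\le C/(n\ell)$. Choose $n$ so that $n\ell$ is a sufficiently large constant times $R^{1/4}$. Then~\eqref{cacc} and~\eqref{poinc} give
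$$E_k\le\tfrac12E_{k+n}+e^{-c\ell}\qquad\text{whenever }k+n\le k_0.$$
Iterating this $cR^{3/4}$ times yields $E_1\le e^{-c\ell}$. By~\eqref{poinc}, $\mathrm E\|u\|_{H^1(D_1)}^2\le e^{-c\ell}$.

This proves the statement for $\phi^\circ(f)$. The values of $S^\circ(f)$ at $\phi_1$ and $\phi_2$ differ by $(\phi_1+\phi_2)^\circ(fu)$, which is at most $\|\phi_1+\phi_2\|_{H^{-1}(D)}\|\nabla(fu)\|_{L^2}$ in absolute value. Its mean is thus at most $L^Ce^{-c\ell}$.
\end{proof}

\section{Negative moments of $W$}\label{s5}

We keep the setting of Section~\ref{s4}. Fix a smooth non-negative function $\vartheta$, vanishing on $[1,\infty)$, with $\int_{\R^2}\vartheta(|x|^2)dx=1$. For $p,y\in\Sigma_L$ put
$$f_p(y)=\frac{\vartheta(d(p,y)^2)}{\int\vartheta(d(q,y)^2)\,d{\rm vol}(q)},\qquad\text{so that}\qquad\int f_p(y)\,d{\rm vol}(p)=1.$$

\begin{lemma}\label{local}
Let $\Phi$ be $\phi$ or $S$. There are numbers $\alpha_0,\alpha_1$, depending continuously on $(m,\mu)$ and otherwise only on $\Phi$, $\gamma$ and $R$, such that
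$$\nu_1[\Phi(1)]=\alpha_0A+2\pi\alpha_1\chi+O(R^CL^{-1}).$$
\end{lemma}

\begin{proof}
By~\eqref{chart}, in the normal chart at $p$ we have
$$f_p(x)e^{2\sigma(x)}=\vartheta(|x|^2)+K(p)\vartheta_1(x)+O(L^{-3})$$
with a function $\vartheta_1$ determined by $\vartheta$. Similarly, $\tilde\sigma=-\frac14K(p)\psi_0(x/R)|x|^2+O(R^3L^{-3})$. By (F1), \eqref{U} and Lemma~\ref{crude}(b), on $\mathbb T_R$
$$\Phi(f_p)=F_0+K(p)F_1+F_2,\qquad U=K(p)U_1+U_2.$$
Here $F_0,F_1,U_1$ depend neither on $\Sigma$ nor on $p$. Under $\nu_0$, the $L^2$-norms of $F_0,F_1,L^3F_2$ and the $\psi$-norms of $U_1,L^3U_2$ are at most $R^C$. Expanding $e^{-U}$ to first order,
$$\nu_2[\Phi(f_p)]=\nu_0[F_0]+K(p)\big(\nu_0[F_1]-{\rm Cov}_{\nu_0}(F_0,U_1)\big)+O(R^CL^{-3}).$$
By Proposition~\ref{mix} the same holds for $\nu_1$. Now integrate over $p$ and use the Gauss--Bonnet formula $\int K=2\pi\chi$.
\end{proof}

\begin{prop}\label{moments}
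There are $\kappa,\rho\in(0,\infty)$, depending only on $\gamma$, such that, with $t=\gamma^2s/4$ and $\Lambda=2\rho^\chi\sqrt{\Det}$,
$$\E W^{-s}=\Lambda\,t^{-\chi/12}\kappa^{-t}\,\Gamma(1+t)\big(1+O(s^{-1/4})\big)\qquad\text{as }s\to\infty.$$
\end{prop}

\begin{proof}
By differentiation and~\eqref{ward},
$$\frac{\partial\log Z}{\partial(m^2)}=-\frac{\nu_1[S(1)]}{4\pi},\qquad\frac{\partial\log Z}{\partial\log\mu}=-A+\frac{m^2}{2\pi\gamma}\nu_1[\phi(1)].$$
Integrate along the path~\eqref{path}, whose length in these variables is $1+\log^2R$, and apply Lemma~\ref{local}. At $(m,\mu)=(1,0)$ the measure is Gaussian and the mean of $M(1)$ is at most $L^C$. So Jensen's inequality gives $0\le\log Z(1,0)-\log Z(1,\mu_R)\le\mu_RL^C$.

Take $R=2^{\delta j}$. We conclude that there are numbers $\mathbf a_j,\mathbf b_j$, independent of $\Sigma$, such that
$$\log\frac{Z(0,1)}{Z(1,0)}=\mathbf a_jL^2+\mathbf b_j\chi+O(L^{-1/2})\qquad\text{for }L\in[2^j,2^{j+2}].$$
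Consecutive intervals overlap. Taking $\Sigma$ to be a torus gives $\mathbf a_{j+1}-\mathbf a_j=O(2^{-5j/2})$. Taking it to be a sphere then gives $\mathbf b_{j+1}-\mathbf b_j=O(2^{-j/2})$. Hence the two sequences have limits $\mathbf a,\mathbf b$, and for every $\Sigma$
$$\log\frac{Z(0,1)}{Z(1,0)}=\mathbf aA+\mathbf b\chi+O(A^{-1/4}).$$
On the other hand, integrating over $z$ and using Lemma~\ref{gauss},
\begin{align*}
Z(1,0)&=\frac{2\pi}{\sqrt A}\,e^{\pi\gamma^2A}\,\E e^{-S_X(1)/4\pi}\\
&=2\pi\sqrt{\Det}\;A^{-\chi/12}e^{(\pi\gamma^2+c_1)A}\big(1+O(1/A)\big).
\end{align*}
Put $A=s$ in~\eqref{ZW}. By Stirling's formula, with $\mathbf a'=\mathbf a+\pi\gamma^2+c_1+1$,
$$\E W^{-s}=\gamma\sqrt{2\pi s}\,\sqrt{\Det}\;s^{t-\chi/12}e^{\mathbf a's+\mathbf b\chi}\big(1+O(s^{-1/4})\big).$$
Since $\gamma\sqrt{2\pi s}=2\sqrt{2\pi t}$, this is the required formula with $\rho=e^{\mathbf b}(\gamma^2/4)^{1/12}$ and $\kappa=\frac{\gamma^2}4e^{-1-4\mathbf a'/\gamma^2}$.
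\end{proof}

\section{Proofs of the main theorems}\label{s6}

\begin{proof}[Proof of Theorem~\ref{main1}]
Let $Y=\kappa W^{-4/\gamma^2}$ and $T(y)=\P\{\log Y>y\}$. The logarithms of the martingale approximations of $W$ are convex functions of the $\xi_j$, so $T$ is log-concave by Pr\'ekopa's theorem. By Proposition~\ref{moments},
$$J(t):=\int_\R e^{ty}T(y)\,dy=\frac{\E Y^t}t\sim\Lambda t^{-\chi/12}\Gamma(t).$$
Consider the log-concave probability densities
$$q_t(x)=\frac{e^{ty}T(y)}{\sqrt t\,J(t)},\qquad y=\log t+\frac x{\sqrt t}.$$
The moment generating function of $q_t$ at $\lambda$ is $t^{-\lambda\sqrt t}J(t+\lambda\sqrt t)/J(t)$, which tends to $e^{\lambda^2/2}$.If log-concave densities converge weakly to a density, then they converge almost everywhere~\cite[Proposition 2]{CS}. Since $\log q_t$ is concave and its limit is finite on $\R$, the convergence is locally uniform. Thus $q_t(0)\to(2\pi)^{-1/2}$, that is,
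$$\P\{Y>t\}\sim\frac{J(t)}{\sqrt{2\pi}\,t^{t-1/2}}\sim\Lambda t^{-\chi/12}e^{-t}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
Let $s=\omega/(\gamma^2\theta)$ and $t=\gamma^2s/4=\omega/(4\theta)$. By Proposition~\ref{moments}, the $\P_s$-means of $W(t/\kappa)^{\gamma^2/4}$ and of its reciprocal both tend to one. Hence this variable tends to one in $\P_s$-probability.

Tilt the joint law of $(X,\mathcal N)$ by $\WW^{-s}$. Then $X$ has law $\P_s$, and $\mathcal N$ is an independent Gaussian variable with mean $-\gamma\theta s$ and variance $\theta$. By~\eqref{omega},
$$\log(\WW/\e)=\gamma(\mathcal N+\gamma\theta s)+\log\big(W(t/\kappa)^{\gamma^2/4}\big).$$
So the tilted density $q$ of $\log(\WW/\e)$ converges uniformly to the centred Gaussian density with variance $\gamma^2\theta$. Therefore
\begin{align}\label{tilt}
\P\{\WW<\e\}=\e^s\,\E\WW^{-s}\int_{-\infty}^0e^{sy}q(y)\,dy\sim\frac{\e^s\,\E\WW^{-s}}{s\gamma\sqrt{2\pi\theta}}.
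\end{align}
Now $\E\WW^{-s}=e^{\gamma^2\theta s^2/2}\E W^{-s}$ and $\e^s=e^{-\gamma^2\theta s^2}(\kappa/t)^t$. By Proposition~\ref{moments} and Stirling's formula, the right-hand side of~\eqref{tilt} is equivalent to
$$\frac{\gamma\Lambda}{2\sqrt\omega}\,t^{-\chi/12}\exp\Big\{-\frac{\omega^2}{2\gamma^2\theta}-t\Big\}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
Take $s=4\kappa\gamma^{-2}\e^{-4/\gamma^2}$ for the first statement and $s=\omega/(\gamma^2\theta)$ for the second. Let $E$ be an event determined by $X$. Since $1_{\{W<\e\}}\le\e^sW^{-s}$, and likewise for $\WW$, Theorem~\ref{main1}, Proposition~\ref{moments} and~\eqref{tilt} bound the conditional probability of $E$ by $Cs\,\P_s(E)$ in both cases. The sequence $d_n$ is non-decreasing. So it suffices to find constants $c_\eta,C_\eta>0$ such that
\begin{align}
\P_s\{d_n>\eta\}&\le e^{-cs}\qquad\text{if }4^n\le c_\eta s,\label{early}\\
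\P_s\{d_n\le\eta\}&\le e^{-s}\qquad\ \text{ if }4^n\ge C_\eta s.\label{late}
\end{align}

To prove~\eqref{early}, take $L^2=s$ and $(m,\mu)=(0,1)$. By~\eqref{ward},
$$\nu_1[M(f_p)]=\int f_p+\frac1{2\pi\gamma}\nu_1[\phi^\circ(\Delta^\circ f_p)].$$
The last expectation vanishes under $\nu_0$ by translation invariance. By Proposition~\ref{mix} and the bound on $U$, it is $o(1)$ under $\nu_1$. Thus $\nu_1[M(f_p)]\to1$ uniformly in $p$.

Let $O\subset\Sigma$ be a union of triangles of $\mathcal T_n$. On $\Sigma_L$, its indicator dominates the integral of $f_p$ over the points $p$ at distance more than one from the complement of $O$. Hence, for small $c_\eta$,
$$a_O:=\E_s\bar M(O)\ge|O|-C2^n/L-o(1)\ge|O|-\eta/4.$$
By Pr\'ekopa's theorem, $t\mapsto\log\E_s(1+(e^t-1)\bar M(O))^{-s}$ is concave, so it is at most $-st\,a_O$ for $t\ge0$. Markov's inequality with $t=\eta/8$ gives
$$\P_s\{\bar M(O)\le a_O-\eta/4\}\le e^{-s\eta^2/64}.$$
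If $d_n>\eta$, then $\bar M(O)<|O|-\eta/2$ for one of at most $2^{C4^n}$ sets $O$. This proves~\eqref{early}, after decreasing $c_\eta$.

To prove~\eqref{late}, consider the $N\asymp4^n$ triangles of $\mathcal T_{n-2}$. In the $i$-th of them, let $Q_i\in\mathcal T_n$ be the central triangle and $Q_i'\in\mathcal T_n$ a corner one. Choose a Lipschitz function $\psi_i$ supported in the $i$-th triangle, equal to one on $Q_i$ and to zero on $Q_i'$, with bounded Dirichlet energy. These functions are orthogonal in the Dirichlet inner product. So, under $\P$ and modulo constants, $X=X'+\sum_i\xi_i'\psi_i$, where $X'$ and the $\xi_i'$ are independent and the $\xi_i'$ are Gaussian with variances at least $c$. Given $X'$, the variables $\log(\bar M(Q_i)/\bar M(Q_i'))$ are therefore independent Gaussian variables with variances at least $c$.

If $d_n\le\eta$, then at least $N/2$ of them lie within $C\eta$ of $\log(|Q_i|/|Q_i'|)$. For small $\eta$ it follows that
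$$\P\{d_n\le\eta\}\le2^N(C\eta)^{N/2}\le e^{-N}.$$
Finally, by the Cauchy--Schwarz inequality and Proposition~\ref{moments},
$$\P_s(E)\le\P(E)^{1/2}\,\frac{(\E W^{-2s})^{1/2}}{\E W^{-s}}\le e^{Cs}\,\P(E)^{1/2}.$$
This gives~\eqref{late} for large $C_\eta$.
\end{proof}

\end{document}
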